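\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cX}{\mathcal X}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\GW}{GW}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{The Colliot-Th\'el\`ene--Panin conjecture on parabolic subgroups}
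\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Colliot-Th\'el\`ene--Panin conjecture predicts that a reductive group scheme over a regular local ring has a parabolic subgroup of every type that occurs over the fraction field. We prove it for all regular local rings, with no restriction on the ramification or on the residue characteristic. In particular, the Grothendieck--Serre conjecture holds for quasi-split groups over all regular local rings.
\end{abstract}

\maketitle

\section{Introduction}

This paper carries the results of \cite{Pan09,PP10,PGT26,Tur26} over from quadrics to all projective homogeneous schemes. Our aim is the following generalization of the Colliot-Th\'el\`ene conjecture on quadratic forms \cite{CT79}. It is formulated in \cite[\S9]{Ces22} and recalled in \cite{PGT26}. Theorem \ref{main} proves it in full.

\begin{conjecture}[Colliot-Th\'el\`ene, Panin]\label{conj}
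Let $G$ be a reductive group scheme over a regular local ring $R$ with fraction field $K$. Every type of parabolic subgroup that occurs in $G_K$ occurs in $G$.
\end{conjecture}

By a \emph{flag scheme} we mean the scheme of parabolic subgroups of a fixed type in a reductive group scheme. It is smooth and projective. Types are sections of a finite \'etale scheme, so they extend from $K$ to $R$. Hence the conjecture is equivalent to the following statement.

\begin{theorem}\label{main}
Let $Q$ be a flag scheme over a regular local ring $R$ with fraction field $K$. If $Q(K)\neq\varnothing$, then $Q(R)\neq\varnothing$.
\end{theorem}

In the following corollaries, $R$ and $K$ are as in the theorem.

\begin{corollary}
Let $q$ be a quadratic form over $R$ of rank at least $3$ that defines a smooth projective quadric. If $q$ is isotropic over $K$, then it is isotropic over $R$. Here $2$ need not be invertible.
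\end{corollary}
\begin{proof}
The quadric is a flag scheme of $\mathrm{SO}(q)$.
\end{proof}

\begin{corollary}\label{levi}
Every reductive $R$-group $G$ has a parabolic subgroup $P$ such that $P_K$ is minimal. If $L$ is a Levi subgroup of $P$, then every generically trivial $G$-torsor is induced from a generically trivial $L$-torsor.
\end{corollary}
\begin{proof}
Theorem \ref{main} gives $P$. If $\mathcal E$ is generically trivial, it also gives a section of the flag scheme $\mathcal E/P$. So $\mathcal E$ reduces to $P$, and then to $L$. The map $H^1(K,L)\to H^1(K,G)$ is injective \cite[XXVI, 2.3, 5.10]{SGA3}.
\end{proof}

\begin{corollary}[Grothendieck--Serre for quasi-split groups]
Let $G$ be a reductive $R$-group such that $G_K$ is quasi-split. Then $G$ is quasi-split, and every generically trivial $G$-torsor is trivial.
\end{corollary}
\begin{proof}
In Corollary \ref{levi} the group $L$ is a torus, so \cite[Theorem 4.1]{CTS87} applies.
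\end{proof}

\begin{remark}
Corollary \ref{levi} reduces the Grothendieck--Serre conjecture to groups whose adjoint generic fiber is anisotropic. We do not settle that case.
\end{remark}

For quadrics, Theorem \ref{main} is due to Panin in equal characteristic zero \cite{Pan09}, and Panin and Pimenov treated positive characteristic \cite{PP10}. When $2$ is invertible, Panin and Gaidai-Turlov settled unramified rings \cite{PGT26}, and Tursunbaev settled all regular semilocal domains \cite{Tur26}. For Borel subgroups, the theorem is known over rings containing a field \cite[Theorem 9.5]{Ces22} and over unramified rings \cite{Liu26}. The Grothendieck--Serre conjecture is known for unramified rings \cite{Liu26}, and for quasi-split groups in dimension two \cite{Guo26}. Further special cases of Conjecture \ref{conj} are listed in \cite{PGT26}, where it is noted that the conjecture was open even for local rings of smooth varieties.

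The proof has two independent parts. Lemma \ref{multisections} produces \'etale multisections of $Q$ of coprime degrees. It follows \cite{PP10,Tur26}, but uses a birational complete intersection model instead of an alteration, so no prime has to be inverted. The second part is a substitute for Springer's theorem. For a semilocal ring $A$ and a finite set of variables $T$, let $A(T)$ be the localization of $A[T]$ at the primitive polynomials.

\begin{theorem}\label{springer}
Let $Q$ be a flag scheme over a Noetherian local ring $A$. Assume that
\begin{enumerate}
\item $Q$ has a point over the residue field of every prime ideal of $A$;
\item for some $T$, it has points over two finite \'etale $A(T)$-algebras of coprime degrees.
\end{enumerate}
Then $Q(A)\neq\varnothing$.
\end{theorem}

Condition (2) alone does not suffice, even over a field \cite{Par05}. We use it to prove the geometric Theorem \ref{geom}, which allows us to patch the points given by (1).

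The following notation is fixed throughout. The group $G$ of a flag scheme $Q$ is taken to be semisimple and simply connected, with no factor acting trivially on $Q$. We write $X$ for the smooth affine scheme of pairs $(P,P^-)$, where $P\in Q$ and $P^-$ is opposite to $P$. A \emph{homotopy} over a ring $B$ is an element $H\in X(B[t])$. It is \emph{stationary modulo} an ideal $I$ if $H\equiv H(0)$ modulo $I$. We use two standard facts from \cite[XXVI, \S\S2, 4, 5]{SGA3}.
\begin{itemize}
\item[(F1)] For every ring $B$, the map $X(B)\to Q(B)$ is surjective, and any two points of a fiber are homotopic.
\item[(F2)] A point $o=(P,P^-)$ identifies $X$ with $G/L$, where $L=P\cap P^-$. Over a semilocal base, the unipotent radicals $U^\pm$ are affine spaces, and $U^-U^+o$ is a fiberwise dense open affine space in $X$. For every semilocal algebra $B$ over the base, $X(B)=U^+(B)U^-(B)U^+(B)o$.
\end{itemize}
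Sheaves and their cohomology are taken in the Nisnevich topology.

\section{Reduction to Theorem \ref{springer}}

\begin{definition}
A \emph{crossing model} of a finitely generated field $K$ is an integral projective $\Z$-scheme $Y$ with function field $K$, together with finitely many effective Cartier divisors $D_i$, subject to two conditions. The local rings of $Y$ are complete intersections. At every $y\in Y$, the equations $x_1,\dots,x_r$ of the $D_i$ through $y$ form a regular sequence.

An element $g\in K^\times$ is a \emph{monomial} if $\dv g=\sum n_iD_i$. It is \emph{nondegenerate at $y$} if $g=x^\alpha g'$, where $\alpha\in\Z^r$ and $g'\in\mathcal O_y$ is a nonzerodivisor modulo $(x_1,\dots,x_r)$.
\end{definition}

Suppose that $g$ is nondegenerate everywhere. Its exponents are then locally constant along the $D_i$. After splitting the $D_i$ into connected components, we get $\dv g=\sum n_iD_i+D_g$ with $D_g$ effective. Adding $D_g$ to the family gives another crossing model.

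An \emph{elementary blow-up} is the blow-up of some $D_i\cap D_j$, $i\ne j$. If $D_0$ is its exceptional divisor, the new family consists of $D_0$, $D_i-D_0$, $D_j-D_0$ and the pullbacks of the other divisors.

\begin{lemma}\label{blowups}
\leavevmode
\begin{enumerate}
\item Elementary blow-ups preserve crossing models, monomials and nondegeneracy.
\item After elementary blow-ups, the exponents of a given finite set of monomials are totally ordered at every point.
\item Let $g$ be a sum of monomials whose exponents at $y$ are distinct. If these monomials are ordered as in (2), then $g$ becomes nondegenerate at every point over $y$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Over a point $y$ of the center, a chart is $\mathcal O_y[u]/(x_2-x_1u)$, which is a complete intersection. Its quotient by $x_1$ is $(\mathcal O_y/(x_1,x_2))[u]$. The sequence $u,x_3,\dots,x_r,g'$, with units omitted, is regular on each local ring of this quotient.

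(2) This is Goward's algorithm \cite{Gow05}. It suffices to treat two monomials. Let $\sum c_iD_i$ be the divisor of their ratio. Call $(i,j)$ bad if $D_i$ meets $D_j$ and $c_ic_j<0$. Its weight is the pair $|c_i|,|c_j|$ in decreasing order. Blow up a bad pair of lexicographically largest weight, say with $c_i\geq-c_j>0$. This pair disappears, and $0\leq c_0<c_i$. Every new bad pair $(0,l)$ has smaller weight than the old bad pair $(i,l)$. So the process terminates.

(3) A chart over $y$ has the form $\mathcal O_y[u_1,\dots,u_r]/(x_i-u^{a_i})$, where the matrix $(a_i)$ lies in $\GL_r(\Z)$. Let $y'$ lie over $y$, and let $J$ be the set of $j$ with $u_j(y')=0$. After inverting the other $u_j$, the quotient by $(u_j)_{j\in J}$ is
\[
(\mathcal O_y/(x_1,\dots,x_r))[u_j^{\pm1}: j\notin J].
\]
Divide $g$ by a term with the smallest exponent at $y'$. Its image in this ring is a nonempty sum of distinct Laurent monomials with unit coefficients. Hence it is a nonzerodivisor.
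\end{proof}

The next proof uses $f$-adic expansions, as in MacLane's theory of key polynomials \cite{Mac36}.

\begin{lemma}\label{models}
Let $K$ be a finitely generated field. Every finite subset of $K^\times$ consists of monomials on some crossing model of $K$.
\end{lemma}
\begin{proof}
For a prime field take $\Spec\Z$ or $\Spec\mathbb F_p$. By induction, we may assume that $K$ is a simple extension of a field $k$ for which the lemma holds.

First let $K=k(t)$. Choose a finite set $\Sigma$ of monic irreducible polynomials containing $t$ and the factors of the given elements. We enlarge it so that the following holds. If $f,g\in\Sigma$, $\deg f\leq\deg g$, and
\begin{equation}\label{expansion}
g=\sum g_jf^j,\qquad \deg g_j<\deg f,
\end{equation}
then $\Sigma$ contains the monic irreducible factors of the nonzero $g_j$. Descending induction on $\deg f$ shows that finitely many additions suffice. List $\Sigma$ as $f_1=t,f_2,\dots$ in order of degree.

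Take a crossing model $Y_0$ of $k$ on which the leading coefficients of the given elements and of all the $g_j$ are monomials, ordered as in Lemma \ref{blowups}(2). Equip $\PP^1_{Y_0}$ with the divisors from $Y_0$ and with the sections $0$ and $\infty$. Locally on $Y_0$, each $g\in\Sigma$ is a monomial times a polynomial with a unit coefficient. So $g$ is nondegenerate away from $0$ and $\infty$. Along these sections its terms have distinct exponents. By Lemma \ref{blowups}, after elementary blow-ups all elements of $\Sigma$ are nondegenerate everywhere, and $f_1$ is a monomial.

Suppose that $f_1,\dots,f_{s-1}$ are monomials and that the other elements of $\Sigma$ are nondegenerate everywhere. Put $f=f_s$ and add $D_f$ to the family. Let $g$ be a later element. It is still nondegenerate away from $D_f$. The nonzero coefficients in \eqref{expansion} are monomials for the old family. Hence $g_jf^j$ is a monomial with exponent $j$ along $D_f$. By Lemma \ref{blowups}, further blow-ups make $g$ nondegenerate everywhere. Eventually all elements of $\Sigma$ are monomials.

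Now let $K=k[t]/(f)$ with $f$ monic of degree at least $2$. Represent the given elements by polynomials of smaller degree. Run the same process with $f$ as the last element of $\Sigma$, and stop when $D_f$ is defined. The scheme $D_f$ is a local complete intersection, and none of its components lies in the other divisors. Outside these divisors it is open in a finite flat scheme over an open subset of $Y_0$, with generic fiber $\Spec K$. So $D_f$ is integral with function field $K$. With the restrictions of the other divisors, it is the required model.
\end{proof}

\begin{lemma}\label{multisections}
Let $R$ be a regular local ring essentially of finite type over $\Z$, with fraction field $K$. Let $Q$ be a flag scheme over $R$ with $Q(K)\neq\varnothing$. Then condition (2) of Theorem \ref{springer} holds.
\end{lemma}
\begin{proof}
Write $R$ as a localization of $\Z[c_1,\dots,c_s]\subset K$, and embed $Q$ in a projective space. Apply Lemmas \ref{models} and \ref{blowups}(2) to $1$, the nonzero $c_i$, and the nonzero coordinates of the $K$-point. Both $(1:c_1:\dots:c_s)$ and the $K$-point then define morphisms on the model. Localizing, we get a projective birational morphism $Y\to\Spec R$ and an $R$-morphism $Y\to Q$. Since $R$ is regular and the local rings of $Y$ are complete intersections, $Y\to\Spec R$ is a local complete intersection morphism of virtual relative dimension zero.

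We recall the construction in the proof of \cite[Lemma 2.1]{Tur26}. It applies to any projective local complete intersection scheme $Y$ of virtual relative dimension zero over a local domain, with a morphism to $Q$ and a finite generic fiber of odd degree $d$. Embed $Y$ in $M=Q\times\PP^N$, of relative dimension $c$, and let $\mathcal L$ be very ample on $M$. Blow up $Y$, with exceptional divisor $D$. For a large even $m$, intersect $c$ generic members of $|m\mathcal L-D|$, adjoining their coefficients as variables. The resulting scheme $Y'$ has the same properties as $Y$. If the closed fiber of $Y$ has positive dimension, that of $Y'$ has smaller dimension. Otherwise $Y'$ is finite \'etale.

The generic degree of $Y'$ is $(m\mathcal L-D)^c=m^c\mathcal L^c-d$. We start with $d=1$ and take every $m$ divisible by a given integer $n$. Iteration gives a finite \'etale multisection of degree $\equiv\pm1\pmod n$. Apply this twice, the second time with $n$ equal to the first degree.
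\end{proof}

\section{Auxiliary results}

In this section, $Q$ is a flag variety over an infinite field $\kappa$, and $o\in X(\kappa)$ is a fixed point. All rings are $\kappa$-algebras. Put $B[\Delta^n]=B[u_0,\dots,u_n]/(\sum u_i-1)$ and $\Sing X(B)=X(B[\Delta^\bullet])$. Let $\cX$ be the sheaf of spaces associated with $\Sing X$. We show that $\cX$ is described by actual homotopies. When $L$ has anisotropic factors, homotopies need not lift to $G$, so we argue on $X$ itself.

We use Quillen's dilation trick \cite{Qui76}, which is valid for every affine scheme of finite presentation. Let $q\in X(C)$, and let $H$ be a homotopy over $C_a$ starting at $q$. For large $N$, the homotopy $H(a^Nt)$ comes from a homotopy over $C$ starting at $q$. Moreover, two homotopies with the same initial point that agree after inverting $a$ agree after such a substitution. So finitely many congruences that hold at $t=0$ and over $C_a$ can be imposed over $C$.

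\begin{lemma}\label{isotopy}
Let $J,I_1,\dots,I_r$ be ideals of a ring $C$, and let $q\in X(C)$. Let $H$ be a homotopy over $C$, stationary modulo each $I_i$, with $H(0)\equiv q$ modulo $J$. Then there is a homotopy $H'$, stationary modulo each $I_i$, with $H'(0)=q$ and $H'\equiv H$ modulo $J$.
\end{lemma}
\begin{proof}
Let $\Omega\subset X\times X$ be the open set of pairs $x=(P,P^-)$, $x_1=(P_1,P_1^-)$ with $P_1$ opposite to $P^-$. A unique element of the unipotent radical of $P^-$ carries $P$ to $P_1$. A unique element of the unipotent radical of $P_1$ carries $P^-$ to $P_1^-$. Their product is a morphism $g\colon\Omega\to G$ with $g(x,x_1)x=x_1$ and $g(x,x)=1$.

Since $X$ is affine, there is a function $d$ on $X\times X$ that equals $1$ on the diagonal and vanishes outside $\Omega$. Put $a=d(H(0),q)\in1+J$. Obtain $H'$ by dilating the homotopy $g(H(0),q)H(t)$ over $C_a$.
\end{proof}

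\begin{lemma}\label{kan}
For every ring $B$, the simplicial set $\Sing X(B)$ is a Kan complex. Evaluation at $t=0,1$ is a Kan fibration $\Sing X(B[t])\to\Sing X(B)^2$.
\end{lemma}
\begin{proof}
By Lemma \ref{isotopy}, a point of $X(C[u]/(uJ))$ lifts to $C[u]$ if its image in $X((C/J)[u])$ does. A horn is a morphism on $\{u_1\cdots u_n=0\}\subset\A^n_B$, so the first assertion follows by induction on $n$.

For the second, we must extend a morphism from $\{t(1-t)u_1\cdots u_n=0\}$. By the same induction, it suffices to extend its restriction to $\{t(1-t)=0\}$. This restriction is a pair of points of $X(B[u_1,\dots,u_n])$ whose values at the origin are homotopic. They lie in one component of the Kan complex $\Sing X(B[u_1,\dots,u_n])$, so they are joined by an edge.
\end{proof}

\begin{lemma}\label{localglobal}
Let $C\to B$ be surjective, and let $I\subset C$ be an ideal. Let $H$ be a homotopy over $B$, stationary modulo $I$, and let $q\in X(C)$ lift $H(0)$. Suppose that for every maximal ideal $\mathfrak m$ of $B$, the homotopy $H$ has a lift over $C_{\mathfrak m}$ that is stationary modulo $I$. Then $H$ has a lift over $C$ that starts at $q$ and is stationary modulo $I$.
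\end{lemma}
\begin{proof}
Choose $a_1,\dots,a_r\in C$ generating the unit ideal of $B$, and lifts $H_i$ over $C_{a_i}$ that are stationary modulo $I$. Let $w$ be the tautological point of $X$ over $C[s]\otimes\kappa[X]$. After inverting $a_i$, apply Lemma \ref{isotopy} to $w$, the homotopy $H_i(s+t)$, and the ideal defined by $w=H_i(s)$. Then dilate by $a_i^N$. We obtain homotopies $\Phi_i(w,s,t)$ over $C[s]\otimes\kappa[X]$, starting at $w$ and stationary modulo $I$, such that
\[
\Phi_i(H(s),s,t)=H(s+a_i^Nt)\quad\text{over }B.
\]
Choose $c_i\in C$ with $\sum a_i^Nc_i=1$ in $B$. Put $q_0=q$ and $q_i=\Phi_i(q_{i-1},\,t\sum_{j<i}a_j^Nc_j,\,c_it)$. Then $q_r$ is the required lift.
\end{proof}

We need two known results. The first is Gabber's presentation lemma \cite[Theorem 3.1.1]{CTHK97}. Take a smooth affine variety of dimension $n$ over an infinite field, finitely many of its points, and a divisor $Z$. Then there are an open neighborhood $U$ of the points, an open $V\subset\A^{n-1}$, and an \'etale morphism $U\to\A^1_V$ that maps $Z\cap U$ isomorphically onto a $V$-finite closed subscheme with preimage $Z\cap U$.

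The second concerns a semisimple simply connected group $G'$ over a Henselian dvr $O$ with fraction field $K$:
\begin{equation}\label{cartan}
G'(K)=G'(K)^+G'(O).
\end{equation}
Here $G'(K)^+$ is generated by the $K$-points of the unipotent radicals of parabolic subgroups. See \cite[Lemme 4.5]{Gil09} for isotropic factors; anisotropic factors satisfy $G'(K)=G'(O)$. For $G'=G$, the group $G(K)^+$ is generated by $U^\pm(K)$ \cite[\S6]{BT73}.

\begin{lemma}\label{lifting}
Let $B$ be a localization of a smooth algebra, and let $C\to B$ be surjective. A homotopy $H$ over $B$ lifts to $C$, starting at any given lift of $H(0)$. If $B$ is a field, then $H=g(t)H(0)$ for some $g\in G(B[t])$ with $g(0)=1$.
\end{lemma}
\begin{proof}
We use induction on $\dim B$, following Lindel \cite{Lin81}. By Lemma \ref{localglobal} with $I=C$, we may assume that $B$ and $C$ are local, and it suffices to find any lift.

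Let $B$ be a field. By (F2), we may assume that $H(0)=o$. The pullback of $G\to X$ along $H$ is a generically trivial $L$-torsor on $\A^1_B$. It extends to $\PP^1_B$, so it is trivial on $\A^1_B$ \cite[Corollaire 3.10]{Gil02}. Thus $H=g(t)o$ with $g(0)=1$.

Apply \eqref{cartan} at $t=\infty$ and approximate the unipotent factors by Laurent polynomials. We find $e\in\langle U^\pm(B[t^{\pm1}])\rangle$ with $g^{-1}e\in G(B[t^{-1}])$. Lift $e$ to $\tilde e\in G(C[t^{\pm1}])$. The torsor on $\PP^1_C$ with transition function $\tilde e$ has trivial closed fiber. So it descends to $C$ by \cite[Proposition 3.1]{CF23}, and hence is trivial. Therefore $\tilde e=\tilde g\tilde g'$ with $\tilde g\in G(C[t])$ and $\tilde g'\in G(C[t^{-1}])$. The image of $\tilde g$ lies in $gG(B)$, so $\tilde g\,\tilde g(0)^{-1}$ lifts $g$.

Now let $\dim B>0$. Gabber's lemma gives a local ring $B_0$ of an affine space, an essentially \'etale inclusion $B_0\subset B$, and a nonzero nonunit $h\in B_0$ with $B_0/h=B/h$. Write $B_h$ as a quotient of a polynomial ring. The point $H(0)$ lifts to this ring by (F2), so $H$ lifts by induction. Thus $H=\Phi(z,t)$ for some morphism $\Phi\colon\A^{m+1}_\kappa\to X$ and some $z\in B_h^m$.

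Let $v$ be a tuple of variables. For large $N$, the point $\Phi(z+h^Nv,t)$ is defined over $B[v,t]$. Write $z=z_0+h^Nw$ with $z_0\in(B_0)_h^m$ and $w\in B^m$. Then $\Phi(z_0+h^Nv,t)$ has coefficients in $B\cap(B_0)_h=B_0$, and it gives $H$ at $v=w$. Both $w$ and the homomorphism $B_0\to B$ lift to the local ring $C$. Hence so does $H$.
\end{proof}

\begin{lemma}\label{relative}
Let $B$ be smooth, let $C\to B$ be surjective, and put $\delta=u_0\cdots u_n$. Let $H$ be a homotopy over $B[\Delta^n]$ that is stationary modulo $\delta$. Then $H$ has a lift over $C[\Delta^n]$ that is stationary modulo $\delta$ and starts at any given lift of $H(0)$.
\end{lemma}
\begin{proof}
We check the hypothesis of Lemma \ref{localglobal} at a maximal ideal of $B[\Delta^n]$. By symmetry, we may assume that it does not contain $u_0$. Localize $B$ and $C$ at the primes below it, and put $J=\ker(C\to B)$. The point $H\in X(B[u_1,\dots,u_n,t])$ is homotopic to its value at the origin. That value lifts by (F2). So $H$ has a lift $\tilde H$ by Lemma \ref{lifting}.

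Suppose that $\tilde H$ is independent of $t$ modulo each of $u_1,\dots,u_{i-1}$. Consider $\tilde H|_{u_i=0}((1-s)t)$ as a homotopy in $s$. It is stationary modulo $J$ and modulo each of $u_1,\dots,u_{i-1}$. Its initial point is congruent to $\tilde H$ modulo $u_i$. Apply Lemma \ref{isotopy} and set $s=1$. The result is a lift of $H$ that is independent of $t$ modulo each of $u_1,\dots,u_i$. After $n$ steps, the lift is stationary modulo $u_1\cdots u_n$.
\end{proof}

\begin{lemma}\label{naive}
On smooth $\kappa$-schemes, $\cX$ is $\A^1$-invariant, and it agrees with $\Sing X$ on the affine ones. If $U$ is smooth and affine, every morphism $U\to X$ with the same class in $\pi_0(\cX(U))$ as $o$ factors through an affine space.
\end{lemma}
\begin{proof}
By \cite[Theorem 3.3.4]{AHW17}, the first assertion follows from affine Nisnevich excision. So let $B$ be a smooth domain, let $0\neq h\in B$, and let $B\to B'$ be \'etale with $B/h=B'/h$. By Lemma \ref{kan}, the homotopy pullback of
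\[
\Sing X(B_h)\longrightarrow\Sing X(B'_h)\longleftarrow\Sing X(B')
\]
is a Kan complex with the following $n$-simplices. They are the triples $(x,y,H)$, where $x\in X(B_h[\Delta^n])$, $y\in X(B'[\Delta^n])$, and $H$ is a homotopy from $x$ to $y$ over $B'_h[\Delta^n]$. Suppose that the boundary of such a simplex comes from $\Sing X(B)$. We must deform the simplex into $\Sing X(B)$ without moving its boundary.

Choose generators $z\in(B'_h)^m$ of the $B_h$-algebra $B'_h$. Lemma \ref{relative} lifts $H$ to a homotopy $\Phi(v,t)$ over $B_h[v][\Delta^n]$ that starts at $x$ and is stationary modulo $\delta$. For large $N$, the point $\Phi(z+h^Nv,1)$ is defined over $B'[v][\Delta^n]$. Write $z=z_0+h^Nw$ with $z_0\in B_h^m$ and $w\in(B')^m$, and put $z_s=z-sh^Nw$.

The family $(x,\Phi(z_s,1),\Phi(z_s,t))$ deforms our simplex into one for which $H$ is defined over $B_h$. For such a simplex, $y$ is defined over $B_h\times_{B'_h}B'=B$. The family $(H(s),y,H(s+(1-s)t))$ then deforms it into $y$. Neither family moves the boundary.

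A morphism as in the second assertion is therefore homotopic to $o$. Embed $U$ in an affine space and apply Lemma \ref{lifting}.
\end{proof}

A sheaf of groups is \emph{strongly $\A^1$-invariant} if its $H^0$ and $H^1$ are $\A^1$-invariant. By Morel's theorem, the homotopy sheaves $\pi_c$, $c\geq1$, of a pointed $\A^1$-invariant sheaf of spaces have this property, and their sections are determined at generic points \cite[Theorem 6.1]{Mor12}, \cite{Bac24}. This rests on Gabber's lemma and does not need a perfect field. We will not use strict $\A^1$-invariance.

Let $\cG$ be the sheaf associated with $\Sing G$. The sheaf $\cX$ is connected by (F2). Put $\pi=\pi_1(\cX,o)$. Let $\pi'$ be the image of $\pi_1\cG\to\pi$ under the orbit map, and put $\pi''=\pi/\pi'$. As for any group action, $\pi'$ is central and is preserved by changes of base point.

\begin{lemma}\label{pi1}
The sheaves $\pi'$ and $\pi''$ are abelian and strongly $\A^1$-invariant.
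\end{lemma}
\begin{proof}
A locally trivial fibration with $\A^1$-invariant base and fiber has $\A^1$-invariant total space. Applied to classifying spaces, this shows that the kernel of a homomorphism of strongly $\A^1$-invariant sheaves is strongly $\A^1$-invariant.

All simple factors of $G$ are isotropic, so $H^1(-,G)$ is $\A^1$-invariant on smooth affine schemes. Consequently $B\cG$ is $\A^1$-invariant \cite[\S2 and Theorem 3.3.7]{AHW18}. Hence so is the homotopy quotient of $\cX$ by $\cG$. Let $\Pi$ be its fundamental sheaf. Then $\pi''=\ker(\Pi\to\pi_1B\cG)$ and $\pi'=\ker(\pi\to\pi'')$ are strongly $\A^1$-invariant.

It remains to show that $\pi''(B)$ is abelian when $B$ is a function field. The action of $G$ gives a homomorphism $\rho\colon L\to\Pi$. By Lemmas \ref{kan} and \ref{lifting}, every element of $\pi(B)$ is represented by a loop $g(t)o$, with $g(0)=1$ and $l=g(1)\in L(B)$. Its image in $\Pi$ is $\rho(l)$, up to a convention on inverses. Projecting $g(t)$ from the big cell $U^-LU^+$ gives $l(t)\in L(B(t))$, regular at $0$ and $1$, with $l(0)=1$ and $l(1)=l$.

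For $l'\in L(B)$, the commutator $c(t)=[l(t),l']$ lies in the derived group of $L$, which is simply connected. The homomorphism $\rho$ kills unipotent radicals, since $\Pi$ is $\A^1$-invariant. By \eqref{cartan}, $\rho(c)$ extends over the Henselization of every closed point of $\A^1_B$. Thus $\rho(c)\in\Pi(\A^1_B)=\Pi(B)$, and $\rho([l,l'])=\rho(c(0))=1$.
\end{proof}

\section{Geometric lemma}

\begin{theorem}\label{geom}
Let $Q$ be a flag variety over an infinite finitely generated field $k$, and put $F=k(X)$. Assume that $Q$ has points over two finite \'etale $k$-algebras of coprime degrees. Then there is a dense open $U\subset X$, defined over $k$, such that the inclusion $U_F\to X_F$ factors through an affine space over $F$.
\end{theorem}

The point is that $U$ is defined over $k$, although $X(k)$ may be empty.

Let $\cC$ be the site of regular separated $k$-schemes of finite type over all of whose residue fields $Q$ has a point. We extend sheaves to limits of such schemes by continuity. We define $\cX$ and $\cG$ on $\cC$ as before. Let $O$ be a Henselian local ring of an object of $\cC$. Since the prime field is perfect, $O$ has a coefficient field $\kappa$, and $O\cong\kappa[x_1,\dots,x_r]^h_{(x)}$. In general $\kappa$ does not contain $k$.

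\begin{definition}
An abelian sheaf $M$ on $\cC$ is \emph{admissible} if the following holds for all such $\kappa\subset O$. On the $O$-schemes that are essentially smooth over $\kappa$, the sheaf $M$ is isomorphic to a strongly $\A^1$-invariant sheaf on smooth $\kappa$-schemes.
\end{definition}

The functors $H^0(-,M)$ and $H^1(-,M)$ are then $\A^1$-invariant on $\cC$, because this can be checked over Henselian local rings. Most of this section is devoted to proving that $H^j(\cC,M)=0$ for $j\geq2$.

Fix a prime $\ell$. Given a finite \'etale $k$-algebra $E$, a \emph{coefficient functor} $N$ assigns a $\Z_{(\ell)}$-module to each finite \'etale $k$-algebra that admits a homomorphism from $E$. It is covariant and preserves finite products. Let $\check C(N)$ be the complex $N(E^{\otimes(\bullet+1)})$, with cohomology $\check H^j(N)$. We call $N$ \emph{acyclic} if $\check H^j(N)=0$ for $j>0$.

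\begin{lemma}\label{cover}
One can choose $E$ with $X(E)\neq\varnothing$ such that
\begin{enumerate}
\item the trace forms $\Tr_{k'/k}\langle a\rangle$, where $k'$ is a field factor of $E$ and $a\in k'^\times$, span $\GW(k)\otimes\Z_{(\ell)}$;
\item there is an integer $d$ such that $\check H^j(N)=0$ for all $N$ and all $j>d$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Gamma_0$ be the Galois group of a finite Galois extension that splits both given algebras. A subgroup of prime power order has a fixed point in one of the two corresponding $\Gamma_0$-sets. So $X$ has a point over its fixed field.

If $\ell=2$ or $k$ has no orderings, put $\Gamma=\Gamma_0$ and $S=\varnothing$. Otherwise, let $\Gamma$ be a finite quotient of the absolute Galois group lying over $\Gamma_0$, and let $S\subset\Gamma$ be the image of the set of involutions. This set is closed. By Artin--Schreier theory, the centralizer of each involution has order $2$. By compactness, we can choose $\Gamma$ so that $1\notin S$ and so that, for each $\sigma\in S$, the centralizer $Z_\sigma$ and the group $\langle\sigma\rangle$ have the same image in $\Gamma_0$.

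Let $\mathcal F$ consist of the $\ell$-subgroups of $\Gamma$ and of the groups $\langle\sigma\rangle\times P$, where $\sigma\in S$ and $P\subset Z_\sigma$ is an $\ell$-group. Their images in $\Gamma_0$ have prime power order. Let $E$ be the product of their fixed fields. Then $X(E)\neq\varnothing$.

(1) The forms span an ideal. A maximal ideal of $\GW(k)\otimes\Z_{(\ell)}$ is the kernel of the rank modulo $\ell$ or, for odd $\ell$, of a signature modulo $\ell$. A Sylow subgroup gives a trace form of rank prime to $\ell$. A given ordering of $k$ extends to the fixed field $k'$ of some $\sigma\in S$. A suitable product of forms $\langle1,a\rangle$ over $k'$ has signature a power of $2$ at one extension and $0$ at the others. The signature of its trace is a power of $2$. So the ideal is the unit ideal.

(2) The groups $\check H^j(N)$ are the Bredon cohomology groups of the classifying space $\mathbf E_{\mathcal F}\Gamma$. Write $\mathbf E_\ell$ for the classifying space of the family of $\ell$-subgroups. Comparing fixed points, we see that $\mathbf E_{\mathcal F}\Gamma$ is the homotopy pushout of
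\[
\mathbf E_\ell\Gamma\longleftarrow\coprod_\sigma\Gamma\times_{Z_\sigma}\mathbf E_\ell Z_\sigma\longrightarrow\coprod_\sigma\Gamma\times_{Z_\sigma}\mathbf E_\ell(Z_\sigma/\langle\sigma\rangle),
\]
where $\sigma$ runs over $S$ up to conjugacy. For every finite group, the constant functor $\Z_{(\ell)}$ on the orbit category of its $\ell$-subgroups has a finite projective resolution \cite[Theorem B]{HPY13}; see also \cite{JMO92}. The Mayer--Vietoris sequence now gives (2).
\end{proof}

Fix such an $E$ and an admissible sheaf $M$. Let $M[B]$ denote the coefficient functor $E'\mapsto M(B\otimes_kE')\otimes\Z_{(\ell)}$. Below, $k_1$ is any finitely generated extension of $k$. We write $\hat\Delta^n_{k_1}$ for the semilocal ring of $\Delta^n_{k_1}$ at its vertices.

\begin{lemma}\label{milnor}
The functor $M[k_1(t)]/M[k_1]$ is acyclic. If $X(k_1)\neq\varnothing$, then its $\check H^0$ is $(M(k_1(t))/M(k_1))\otimes\Z_{(\ell)}$.
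\end{lemma}
\begin{proof}
We consider all finite \'etale $E'$ such that $X(k_1\otimes E')\ne\varnothing$. By $\A^1$-invariance,
\[
M(k_1(t)\otimes E')/M(k_1\otimes E')=\bigoplus_zH^1_z(O_z\otimes E',M).
\]
Here $z$ runs over the closed points of $\A^1_{k_1}$, and $O_z$ is the Henselization.

Let $\varpi$ be a uniformizer of $O_z$, and put $D=\Spec O_z[s,u]/(su-\varpi)$. Restriction to $s=1$ and to $s=0$ gives maps, natural in $E'$,
\[
H^1_z(O_z\otimes E',M)\longleftarrow H^1_{\{u=0\}}(D\otimes E',M)\longrightarrow H^1_{\{0\}}(\A^1_{k(z)\otimes E'},M).
\]
Both are bijective. To check this, write a factor of $O_z\otimes E'$ as $\kappa[\varpi]^h_{(\varpi)}$. By admissibility and excision, the maps become two restrictions from $H^1_{\A^1\times0}(\A^2_\kappa)$ to $H^1_{\{0\}}(\A^1_\kappa)$, with strongly $\A^1$-invariant coefficients. So the summand at $z$ is isomorphic to the functor
\[
N(E')=H^1_{\{0\}}(\A^1_{k(z)\otimes E'},M)=H^1(\PP^1_{k(z)\otimes E'},M).
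\]

By \cite[\S7.3]{Mor12} and \cite{Caz12}, $N(E')$ is a $\GW(k)$-module on which a pointed rational function $f/g\colon\PP^1\to\PP^1$ acts by its B\'ezout form. Let $k'=k[t]/(f)$ be a factor of $E$. The B\'ezout form of $f/g$ is then $\Tr_{k'/k}\langle g/f'\rangle$, and every form $\Tr_{k'/k}\langle a\rangle$ arises in this way. Pullback along $f/g$ factors through $H^1_{\{f=0\}}(\PP^1_{k(z)\otimes E'},M)$. By excision, this group is $N'(k'\otimes E')$ for a functor $N'$ on \'etale $k'$-algebras.

By Lemma \ref{cover}(1), $N\otimes\Z_{(\ell)}$ is thus a retract of a finite sum of functors $N'(k'\otimes-)\otimes\Z_{(\ell)}$. For each of them the augmented \v{C}ech complex is contractible, because $k'$ is a factor of $E$. Both assertions follow.
\end{proof}

\begin{lemma}\label{semilocal}
The functor $M[\hat\Delta^n_{k_1}]/M[k_1]$ is acyclic.
\end{lemma}
\begin{proof}
For $j\geq1$, consider
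\[
\check H^j(M[k_1])\longrightarrow\check H^j(M[\hat\Delta^n_{k_1}])\longrightarrow\check H^j(M[k_1(t_1,\dots,t_n)]).
\]
The first map is split by a vertex, and the composite is surjective by Lemma \ref{milnor}. So it suffices to show that the second map is injective.

Take a class defined on a neighborhood $U$ of the vertices that vanishes off a divisor $Z$. After shrinking $U$, Gabber's lemma gives an \'etale morphism $U\to\A^1_V$ which is a Nisnevich neighborhood of $Z$, with $Z$ finite over $V$. Shrinking $V$ around the images of the vertices, we find a constant section $a\colon V\to\A^1_V-Z$. By $\A^1$-invariance, $a$ splits restriction from $\A^1_V$ to $\A^1_V-Z$ on both $H^0$ and $H^1$. The Mayer--Vietoris sequence therefore gives
\[
M[U-Z]=M[U]\oplus\ker\bigl(a^*\colon M[\A^1_V-Z]\to M[V]\bigr).
\]
Hence the class vanishes on $U$.
\end{proof}

The next argument uses rational contractibility, as in \cite{Sus03,Lev08}.

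\begin{lemma}\label{generic}
The map $M[k]\to M[F]$ is injective, and its cokernel $N$ is acyclic.
\end{lemma}
\begin{proof}
Let $k'$ be a finitely generated extension of $k$ with $X(k')\neq\varnothing$. We claim that $M(\hat\Delta^\bullet_{k'})\to M(\hat\Delta^\bullet_{k'(t)})$ is an injective quasi-isomorphism.

For $a\in k'$, let $S^n_a$ be the semilocal ring of $\Delta^n\times\A^1$ over $k'$ at the points $(\text{vertex},a)$. Any finite collection of chains and relations in $M(\hat\Delta^\bullet_{k'(t)})$ comes from $M(S_a^\bullet)$ for almost all $a$. Evaluation at $a$ shows that our map is injective on chains and on homology. Now combine the substitution $t\mapsto a+s(t-a)$ with the standard triangulation of $\Delta^n\times\A^1_s$. Vertices are sent to generizations of the points $(\text{vertex},a)$. We obtain a chain homotopy between the restriction $M(S_a^\bullet)\to M(\hat\Delta^\bullet_{k'(t)})$ and evaluation at $a$. This proves the claim.

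By (F2), $X$ is rational over every field where it has a point. So $M[\hat\Delta^\bullet_k]\to M[\hat\Delta^\bullet_F]$ is injective, and its cokernel $N_\bullet$ is an exact complex with $N_0=N$. Each $N_n$ contains $N$ as a direct summand. The quotient $N_n/N$ is acyclic, by Lemma \ref{semilocal} for $k_1=k$ and $k_1=F$. Dividing $N_\bullet$ by the constant simplicial object $N$, we obtain a left resolution
\[
\cdots\longrightarrow N_2/N\longrightarrow N_1/N\longrightarrow N\longrightarrow0
\]
by acyclic functors. For $j\geq1$, dimension shifting identifies $\check H^j(N)$ with $\check H^{j+d}$ of a syzygy. This group vanishes by Lemma \ref{cover}(2).
\end{proof}

\begin{lemma}\label{vanishing}
If $M$ is admissible, then $H^j(\cC,M)=0$ for $j\geq2$.
\end{lemma}
\begin{proof}
Put $F_n=k(X^{n+1})$, so that $F_0=F$. We first show that the complex $M(F_\bullet)$ computes $H^*(\cC,M)$.

Take dense opens $U_n\subset X^{n+1}$ for $0\leq n\leq m$. Going down from $n=m$, shrink $U_{n-1}$ so that it lies in the image of $U_n$ under the projection omitting the last coordinate. Then replace $U_n$ by the set of tuples all of whose subtuples lie in the corresponding $U_i$. The $U_n$ now form a truncated semisimplicial scheme. Moreover, appending a sufficiently general point to a tuple in $U_{n-1}$ gives a tuple in $U_n$.

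For a Henselian local ring $O$ of an object of $\cC$, the set $X(O)$ is dense in the closed fiber. So every cycle of degree less than $m$ in the augmented complex $\Z[U_\bullet(O)]$ bounds its cone over a general point. Thus $\Z[U_m]\to\dots\to\Z[U_0]\to\Z\to0$ is an exact sequence of sheaves. It computes $H^j(\cC,M)$ from the cohomology of the $U_n$ when $j<m-1$. Passing to the limit over the $U_n$ proves the assertion, since fields have no higher Nisnevich cohomology. For $E'$ with $X(E')\neq\varnothing$, the same argument shows that $M(E')\to M(F_\bullet\otimes E')$ is a quasi-isomorphism.

Now fix $\ell$ and tensor all groups with $\Z_{(\ell)}$. Let $\Psi_n$ be the cone of $M(F_n)\to\check C(M[F_n])$. Every coface $F_n\to F_{n+1}$ is purely transcendental. By Lemma \ref{milnor}, it induces a quasi-isomorphism $\Psi_n\to\Psi_{n+1}$. The cosimplicial identities then force all cofaces to agree on cohomology. So the total complex of $\Psi_\bullet$ is quasi-isomorphic to $\Psi_0$. By the previous paragraph, the total complex of $\check C(M[F_\bullet])$ is quasi-isomorphic to $\check C(M[k])$. We obtain a homotopy cartesian square
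\[
\begin{array}{ccc}
M(F_\bullet)&\longrightarrow&\check C(M[k])\\
\downarrow&&\downarrow\\
M(F)&\longrightarrow&\check C(M[F]).
\end{array}
\]
For $j\geq2$ it gives $H^j(\cC,M)\otimes\Z_{(\ell)}\cong\check H^{j-1}(M[F]/M[k])$. This is zero by Lemma \ref{generic}, and $\ell$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{geom}]
The sheaf $\cX$ on $\cC$ is nonempty and connected by (F2). Let $\kappa\subset O$ be as above. By Hensel's lemma, $G_O$ and the type of $Q$ are obtained from their closed fibers by base change along $\kappa\subset O$. So over $O$ the sheaves $\cX$ and $\cG$ become those of Section 3. Any base point over $O$ is equivalent to a constant one.

We construct sections of the Postnikov truncations $\tau_{\leq c}\cX$ over $\cC$ by obstruction theory \cite[\S7.2.2]{Lur09}. The truncation $\tau_{\leq1}\cX$ is a gerbe. By Lemma \ref{pi1}, the groups $\pi'$ and $\pi''$ descend to admissible sheaves on $\cC$. The successive obstructions to a section of the gerbe lie in $H^2(\cC,\pi'')$ and $H^2(\cC,\pi')$.

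For $c\geq2$, a section of $\tau_{\leq c-1}\cX$ defines an abelian sheaf $\pi_c$ on $\cC$. It is admissible by Lemma \ref{naive} and Morel's theorem. The obstruction to lifting the section lies in $H^{c+1}(\cC,\pi_c)$. All these groups vanish by Lemma \ref{vanishing}.

Choose a section $\sigma$ of $\tau_{\leq c}\cX$ with $c\geq\dim X$. Since $\cX(F)$ is connected, $\sigma$ is equivalent to the tautological section $\mathrm{id}_X$ over $F$. Hence this holds over some dense affine open $U\subset X$. Pull back along the two projections of $U_F=U\times_k\Spec F$. The inclusion $U_F\to X_F$ and the constant morphism at the tautological $F$-point both become equivalent to $\sigma$. As $\dim U_F\leq c$, they have the same class in $\pi_0(\cX(U_F))$. Lemma \ref{naive} over $F$ completes the proof.
\end{proof}

\section{Proof of Theorem \ref{main}}

\begin{lemma}\label{minimal}
Let $A$ be a Noetherian local ring with $X(A)=\varnothing$. An ideal that is maximal among those $I$ with $X(A/I)=\varnothing$ is prime.
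\end{lemma}
\begin{proof}
We may assume that this ideal is zero. Suppose that $ab=0$ with $a,b\neq0$. Choose points over $A/a$ and $A/b$. By (F2), we can translate the first so that they agree over $A/(a,b)$. They glue to a point over $A/(aA\cap bA)$. The ideal $aA\cap bA$ has square zero, so the point lifts to $A$, a contradiction.
\end{proof}

\begin{lemma}\label{patching}
Let $(A,\mathfrak m)$ be a Noetherian local domain with fraction field $K\neq A$, and let $U\subset X$ be open. Suppose that $U_K\to X_K$ factors through an affine space, and that $U(A/h)\neq\varnothing$ for all nonzero $h\in\mathfrak m$. Then $X(A)\neq\varnothing$.
\end{lemma}
\begin{proof}
For some nonzero $h\in\mathfrak m$, the factorization $U\xrightarrow{\zeta}\A^m\xrightarrow{\Phi}X$ is defined over $A_h$. Let $\hat A$ be the $h$-adic completion. By smoothness there is $y\in U(\hat A)$. Approximate $\zeta(y)\in\hat A_h^m$ by $z\in A_h^m$. If the approximation is close enough, the coordinates of $\Phi(z)\in X(A_h)$ differ from those of $y=\Phi(\zeta(y))$ by elements of $\hat A$. They therefore lie in $A_h\cap\hat A=A$.
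\end{proof}

\begin{proof}[Proof of Theorem \ref{springer}]
By (F1), we may replace $Q$ by $X$. Let $\bar A$ denote the residue field of $A$.

\emph{Step 1: $\bar A$ is infinite and $T$ is empty.} The hypotheses pass to quotients. By Lemma \ref{minimal}, we may assume that $A$ is a domain with fraction field $K\neq A$, and that $X(A/h)\neq\varnothing$ for all nonzero $h\in\mathfrak m$. Let $A_1,A_2$ be the given \'etale algebras, of degrees $n_1,n_2$.

Let $G_0$ and $X_0$ be the split forms over $\Z$. Let $\Lambda_0\subset\operatorname{Aut}G_0$ be the stabilizer of the type, and put $\Lambda=\Lambda_0\times S_{n_1}\times S_{n_2}$. Choose an embedding $\Lambda\subset\GL_N$ and form
\[
V=(\GL_N\times X_0^{n_1}\times X_0^{n_2})/\Lambda.
\]
This is a smooth $\Z$-scheme \cite{Ana73} with geometrically irreducible fibers. It carries a twisted form $X_V$ of $X_0$, which has points over two finite \'etale covers of degrees $n_1$ and $n_2$.

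Let $k_0$ be the prime field of $K$. Apply Theorem \ref{geom} over the function field of $V\otimes k_0$ and spread out. We obtain a dense open $U_0\subset X_V\otimes k_0$ and morphisms
\[
\zeta\colon U_0\times_VU_0\to\A^m,\qquad\Phi\colon U_0\times\A^m\to X_V,\qquad\Phi(x,\zeta(x,y))=y,
\]
where $\Phi$ is a $V$-morphism. Let $U_V\subset X_V$ be the complement of the closure of $(X_V\otimes k_0)-U_0$. Then $U_V\otimes k_0=U_0$. Moreover, $U_V$ meets every fiber of $X_V\to\Spec\Z$. This is clear if $k_0$ is finite, and for $k_0=\mathbb Q$ it holds because the closure is $\Z$-flat of positive codimension. Let $V^\circ\subset V$ be the open image of $U_V$.

The group $G$, the type, and the algebras $A_i$ define a $\Lambda$-torsor over $A$. Twisting $\GL_N\times X_0^{n_1}\times X_0^{n_2}$ by it gives
\[
\widetilde V\cong\GL_N\times R_{A_1/A}X\times R_{A_2/A}X,
\]
where $R_{A_i/A}$ denotes Weil restriction. There is a surjection $\widetilde V\to V_A$, along which $X_V$ pulls back to $X$. By (F2), the $A$-points of $\widetilde V$ are dense in its closed fiber. So there is a morphism $\Spec A\to V^\circ$ along which $X_V$ pulls back to $X$.

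The pullback $U\subset X$ of $U_V$ is fiberwise dense. By (F2), $U$ has points over $K$ and over every $A/h$. Fixing $x\in U(K)$, we see that $\Phi(x,-)$ and $\zeta(x,-)$ factor $U_K\to X_K$ through an affine space. Lemma \ref{patching} gives $X(A)\neq\varnothing$.

\emph{Step 2: the general case.} Enlarge $T$ so that it is nonempty. Step 1 gives a point over $A(T)$. Substituting suitable powers of one variable $t$, we get $x\in X(A[t]_g)$ with $g$ primitive. If $\bar A$ is infinite, we specialize $t$ and are done.

Let $\bar A$ be finite. As before, we may assume that $A$ is a domain with fraction field $K\neq A$, and that $X(A/h)\neq\varnothing$ for all nonzero $h\in\mathfrak m$. Let $O$ be the semilocal ring of $X$ at the finite set $X(\bar A)$, and let $\xi\in X(O)$ be the tautological point. Consider the sheaf $\cX$ of Section 3 over the infinite field $K$. Call a class trivial if it is the class of a $K$-point. We claim that $\xi$ is trivial over $O_K=O\otimes_AK$.

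By (F2), $\xi$ and $x$ are homotopic over $O(t)$. Hence they are homotopic over $\PP^1_O-D$ for some $O$-finite closed subscheme $D$ containing $\infty$ and $\{g=0\}$. The image of $x$ in $Q(K[t]_g)$ extends to $K[t]$ by properness. By (F1), $x$ is therefore trivial over $K[t]_g$. So $\xi$ is trivial over $(\PP^1_O-D)_K$.

We now use Panin's finite field trick, in the form given in \cite[Lemmas 6.1 and 6.3]{Ces22}. It provides a smooth affine $O$-curve $C$ and \'etale morphisms $\PP^1_O\leftarrow C\to\A^1_O$ with the following properties. The section $\infty$ lifts to $s\in C(O)$. The preimage $Z\subset C$ of $D$ is finite over $O$. The second morphism maps $Z$ isomorphically onto a closed subscheme $Z'$ whose preimage is $Z$.

Glue $\xi$ on $C_K$ with the trivial class on $(\PP^1_O-Z')_K$. We obtain a section of $\cX$ over $\PP^1_{O_K}$ that equals $\xi$ at the image of $s$ and is trivial at $\infty$. These two sections of $\PP^1$ are joined by a chain of affine lines. This proves the claim.

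By continuity, $\xi$ is trivial over $U_K$ for some affine open $U\subset X$ containing $X(\bar A)$. Every point of $X(A/h)$ lies in $U$. Lemmas \ref{naive} and \ref{patching} give $X(A)\neq\varnothing$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \cite{Pop19}, $R$ is a filtered colimit of regular local rings essentially of finite type over $\Z$. The $K$-point of $Q$ is defined over $R_h$ for some $h\neq0$. The scheme $Q$, the element $h$ and the point descend to one of these rings. So we may assume that $R$ is essentially of finite type over $\Z$.

Let $\mathfrak p$ be a prime of $R$. A regular system of parameters of $R_{\mathfrak p}$ defines a chain of dvrs leading from $K$ to the residue field of $\mathfrak p$. Since $Q$ is proper, the $K$-point specializes along this chain. Thus condition (1) of Theorem \ref{springer} holds. Condition (2) holds by Lemma \ref{multisections}. Hence $Q(R)\neq\varnothing$.
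\end{proof}

\end{document}
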